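\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\Oo}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\R}{\mathcal R}
\newcommand{\XX}{\mathbf X}
\newcommand{\TT}{\mathbf T}
\newcommand{\Lo}{\otimes^{\mathbf L}}
\DeclareMathOperator{\trdeg}{tr.deg}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\pr}{pr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Compactifications of concave manifolds]{On meromorphic functions
and compactifications of $q$-concave manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
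Let $F$ be a connected $q$-concave complex manifold of dimension $m$
that carries $m$ algebraically independent meromorphic functions. We
prove that if $m>2q$, then every relatively compact open subset of $F$
embeds in a compact Moishezon manifold with the same field of
meromorphic functions as~$F$. The bound is sharp for every~$q$. In
particular, if a compact submanifold has Griffiths positive normal
bundle and its dimension exceeds its codimension, then the germ of its
neighborhood is algebraizable as soon as its field of meromorphic
functions has maximal transcendence degree.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Andreotti~\cite{And}, the meromorphic functions on a
pseudoconcave manifold form a finitely generated field whose
transcendence degree does not exceed the dimension, just as on a compact
manifold. A compact manifold for which this bound is attained, that is,
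a Moishezon manifold, is an algebraic space~\cite{Artin}. For
pseudoconcave manifolds the corresponding statement is false. The basic
test case, that of a neighborhood of a curve with positive
self-intersection on a surface, has recently received much attention.
Such a neighborhood may have no non-constant meromorphic
functions~\cite{FL}, and it may have two independent ones without being
algebraizable~\cite{FLS,Lv1}. Lvovski~\cite{Lv2} proved that, for a
rational curve, the field is always purely transcendental. So the field
does not even tell the algebraizable neighborhoods from the others.

This raises the question of when a pseudoconcave manifold with enough
meromorphic functions must be a part of an algebraic one. We show that,
for manifolds that are $q$-concave in the sense of Andreotti and Grauert
(Definition~\ref{def:concave}), the dividing line is $\dim F=2q$. Our
main results are the following.

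\begin{theorem}\label{main}
Let $F$ be a connected $q$-concave complex manifold of dimension $m>2q$
whose field of meromorphic functions $\M(F)$ has transcendence
degree~$m$.

Then every relatively compact open subset of $F$ is biholomorphic to an
open subset of a compact Moishezon manifold whose field of meromorphic
functions is~$\M(F)$.
\end{theorem}

\begin{proposition}\label{sharp}
If $q<m\le 2q$, then there exists a connected $q$-concave manifold $F$ of
dimension~$m$ such that $\M(F)\cong\C(T_1,\dots,T_m)$ and some relatively
compact domain in $F$ is not biholomorphic to an open subset of any
Moishezon manifold. One may take for $F$ a neighborhood of a compact
submanifold of codimension~$q$ with Griffiths positive normal bundle, and
for the domain any smaller neighborhood.
\end{proposition}

Here are two consequences of Theorem~\ref{main} and of its proof.

\begin{corollary}\label{cor:nbhd}
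Let $Y$ be a compact connected submanifold with Griffiths positive normal
bundle in a connected complex manifold~$F$. If $2\dim Y>\dim F$ and
$\trdeg\M(F)\ge\dim F$, then some neighborhood of $Y$ is biholomorphic to
an open subset of a compact Moishezon manifold.
\end{corollary}

\begin{corollary}\label{cor:proj}
Let $F$ be a connected $q$-concave manifold of dimension $m>2q$. If $F$
admits a holomorphic mapping with discrete fibers to a projective space,
then the whole of $F$ is biholomorphic to an open subset of a smooth
projective variety.
\end{corollary}

Thus the non-algebraizable surfaces of \cite{FLS,Lv1}, for which $m=2$
and $q=1$, lie on the boundary of the range where such examples exist.
Beyond this range, the field of meromorphic functions detects
algebraizability and determines an ambient compact manifold up to
bimeromorphic equivalence. A local form of algebraicity holds much more
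often.

\begin{theorem}\label{local}
Let $F$ be a connected $q$-concave manifold of dimension $m\ge q+2$ with
$\trdeg\M(F)=m$. Then near every point of $F$ there exist holomorphic
coordinates that are algebraic over~$\M(F)$.
\end{theorem}

For $q=1$, Theorem~\ref{main} follows from the theorem of
Rossi~\cite{Rossi} and Andreotti--Siu~\cite{AS} that a $1$-concave
manifold of dimension at least~$3$ can be compactified. There the hole is
filled with a Stein space built from the holomorphic functions near the
boundary. For $q\ge2$ there may be no such functions except constants.
Andreotti and Tomassini~\cite{AT} embed pseudoconcave manifolds in
projective varieties, but they assume that sections of a line bundle
separate points and give local coordinates. In our situation neither
property is given, and the main work is to obtain substitutes for them.
Curvature conditions that imply $\trdeg\M(F)=m$ on a $q$-concave manifold
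were found by Marinescu~\cite{Mar}.

The hypothesis on $\M(F)$ in Theorem~\ref{main} is clearly necessary. We
do not decide whether it can be omitted in Corollary~\ref{cor:nbhd}.
Falla Luza, Loray and Pereira~\cite{FLP} constructed neighborhoods with
ample normal bundle and without non-constant meromorphic functions in the
opposite range $2\dim Y\le\dim F$.

The proof of Theorem~\ref{main} rests on a comparison of the algebraic
tensor product of two Dolbeault complexes with its completions. Concavity
implies that they have the same cohomology in low degrees. Restricting to
the diagonal, we deduce that meromorphic functions separate general
points. Restricting to correspondences of dimension $m-1$, we deduce that
the algebraic space glued from the charts of Theorem~\ref{local} can be
made separated. Reduction to the diagonal is a classical tool for
subvarieties of small codimension (see~\cite{FH}), and Faltings'
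algebraization of formal vector bundles~\cite{Fal} is a result of a
similar flavor. The examples in Proposition~\ref{sharp} use the old idea
of passing to a covering of a neighborhood (compare
\cite{Rossi,AS,Har,Lv1}); we include them only to show that the bound is
exact.

Section~\ref{sec:gen} collects the known facts about concave manifolds
that we use. In Section~\ref{sec:good} we choose a convenient projective
model of $\M(F)$ and prove Theorem~\ref{local}. Section~\ref{sec:prod}
contains the two cohomological arguments. Theorem~\ref{main} and the
corollaries are proved in Section~\ref{sec:large}, and
Proposition~\ref{sharp} in Section~\ref{sec:small}.

\section*{Notation and conventions}

The ground field is $\C$, and an unadorned $\otimes$ is taken over~$\C$.
We write $\M(Z)$ for the field of meromorphic functions on an irreducible
complex space~$Z$. Algebraic spaces are of finite type and
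quasi-separated, but not necessarily separated.

If $P$ is an effective divisor on a complex manifold $M$, then $\A(M,kP)$
is the Dolbeault complex of smooth $(0,\bullet)$-forms on $M$ with values
in $\Oo(kP)$. We put $\A(M,*P)=\bigcup_k\A(M,kP)$, and $\Oo(*P)$ is the
sheaf of meromorphic functions with poles on~$P$. For divisors $P_1$ on
$M_1$ and $P_2$ on~$M_2$ we put
$P_1\boxplus P_2=P_1\times M_2+M_1\times P_2$.

A meromorphic mapping from a manifold to $\PP^N$ is locally written as
$(s_0:\dots:s_N)$, where the $s_i$ are holomorphic and their common zero
set has codimension at least~$2$. It \emph{contracts} a prime divisor $E$
if the generic rank of its restriction to $E$ is less than $\dim E$.

\section{Concave manifolds: generalities}\label{sec:gen}

The results of this section are classical, and we give only references.
Throughout the paper $q\ge1$. Some of the sources shift $q$ by one or
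count the eigenvalues differently; we follow~\cite{AG}.

\begin{definition}\label{def:concave}
A complex manifold $F$ of dimension $m$ is \emph{$q$-concave} if there
exists a smooth function $\varphi\colon F\to(a,+\infty)$, where
$a\ge-\infty$, such that the sets $\{\varphi\ge c\}$ are compact for all
$c>a$ and, outside a compact set, the Levi form of $\varphi$ has at least
$m-q+1$ positive eigenvalues.
\end{definition}

The normalization of an irreducible closed analytic subset of dimension
greater than $q$ in such a manifold is pseudoconcave in the sense
of~\cite{And}. So the main theorems of that paper give the following.

\begin{theorem}[Andreotti]\label{th:And}
Let $Z$ be an irreducible closed analytic subset of a $q$-concave
manifold, with $\dim Z>q$. Then $\M(Z)$ is finitely generated over~$\C$.
Meromorphic functions on $Z$ are algebraically independent if and only if
their differentials are linearly independent at a general point.
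\end{theorem}

\begin{theorem}\label{th:fin}
Let $F$ be a $q$-concave manifold of dimension $m>q$.

\textup{(1)} If $\mathcal L$ is a holomorphic vector bundle on $F$, then
$H^i(F,\mathcal L)$ is finite-dimensional for $i<m-q$, and the
$\bar\partial$-exact forms are closed in the Fr\'echet space of smooth
$\mathcal L$-valued $(0,m-q)$-forms.

\textup{(2)} If $\mathcal G$ is a coherent analytic sheaf on $F$, then
the cohomology with compact supports $H^i_c(F,\mathcal G)$ is
finite-dimensional for $i>q$.
\end{theorem}

Assertion (1) combines the finiteness theorem of Andreotti and
Grauert~\cite{AG} with the separation theorem of Andreotti and
Vesentini~\cite{AV}; see also~\cite{HL}. For (2) see \cite{AK,Ramis}.

\begin{proposition}[see \cite{Schn}]\label{tubes}
A compact connected submanifold of codimension $q$ with Griffiths
positive normal bundle has a fundamental system of connected $q$-concave
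neighborhoods.
\end{proposition}

\section{Good domains and good models}\label{sec:good}

In this section $F$ is a connected $q$-concave manifold of dimension
$m\ge q+2$, and the field $K=\M(F)$ has transcendence degree~$m$. Note
that $m>2q$ implies $m\ge q+2$.

\begin{definition}
A \emph{good domain} in $F$ is a connected, relatively compact,
$q$-concave open subset $G\subset F$ such that $\M(G)=K$.
\end{definition}

\begin{lemma}\label{lem:good}
Every compact subset of $F$ lies in a good domain.
\end{lemma}

\begin{proof}
Let $G_c$ be the component of $\{\varphi>c\}$ that contains a fixed
point. For $c$ close to $a$, the domains $G_c$ are relatively compact and
$q$-concave, and they exhaust~$F$. By Theorem~\ref{th:And}, each
$\M(G_c)$ is a finite extension of~$K$. These extensions decrease as
$G_c$ grows, and their intersection is~$K$. Hence they are eventually
equal to~$K$.
\end{proof}

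Every smooth projective model $X$ of the field $K$ comes with a
meromorphic mapping $f\colon F\dashrightarrow X$. Its generic rank is $m$
by Theorem~\ref{th:And}.

\begin{proposition}\label{model}
Let $G$ be a good domain. One can choose the model $X\subset\PP^N$ so
that the mapping $f=(s_0:\dots:s_N)$ has the following properties.

\textup{(1)} It contracts no prime divisor of $F$ that meets~$G$.

\textup{(2)} Let $D=X\cap\{z_0=0\}$ and $V=X\setminus D$, and let $P$ be
the divisor of~$s_0$. Then $f\colon G\setminus P\to V$ is a local
biholomorphism.
\end{proposition}

\begin{proof}
The zero divisor of the Jacobian of $f$ extends across the indeterminacy
locus to a divisor on~$F$. Only finitely many of its components meet~$G$.
Choose $X$ so that the sum of their multiplicities is as small as
possible.

Suppose that $f$ contracts a prime divisor $E$ meeting $G$, and let $Z$
be the Zariski closure of $f(E)$. Since $\dim E>q$, Theorem~\ref{th:And}
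shows that $\dim Z$ equals the generic rank of $f|_E$. So $Z$ has
codimension at least~$2$. Let $\sigma\colon X_1\to X$ be a smooth
projective model on which the ideal of $Z$ becomes invertible, and write
$f=\sigma\circ f_1$. The Jacobian of $\sigma$ vanishes on the divisor
$\sigma^{-1}(Z)$, which contains $f_1(E)$. By the chain rule, replacing
$f$ with $f_1$ lowers the multiplicity of $E$ and raises no other
multiplicity. This contradiction proves~(1).

By Theorem~\ref{th:And} again, the images of the components of the
Jacobian divisor that meet $G$ lie in a hypersurface section $D$ of~$X$.
After a Veronese embedding, $D$ is cut out by~$z_0$. This proves~(2).
\end{proof}

We will need P\l oski's parametric form of Artin
approximation~\cite{Pl}, in the following algebraic version.

\begin{theorem}[see \cite{BPR}]\label{Ploski}
Let $y(x)$ be a tuple of convergent power series in $x\in\C^m$ that
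satisfies a system of polynomial equations. Then there exist a tuple
$\mathbf y(x,v)$ of algebraic power series in $(x,v)\in\C^m\times\C^l$
satisfying the same system and a tuple $v(x)$ of convergent power series
such that $v(0)=0$ and $y(x)=\mathbf y(x,v(x))$.
\end{theorem}

\begin{proposition}\label{Nash}
In the setting of Proposition~\ref{model}, near every point of $G$ there
exist holomorphic coordinates in which $f$ is given by algebraic power
series.
\end{proposition}

\begin{proof}
Let $x$ be any coordinates centered at the point. If $s_0(0)\ne0$, then
$f$ is a local biholomorphism and the assertion is clear. Otherwise write
$s_0=\prod g_i^{e_i}$ with pairwise non-associated irreducible
germs~$g_i$. Apply Theorem~\ref{Ploski} to the tuple $(s,g)$ and to the
system consisting of this equation and the homogeneous equations of~$X$.
We obtain algebraic series $\mathbf s(x,v)$ and $\mathbf g(x,v)$ with
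$\mathbf s_0=\prod\mathbf g_i^{e_i}$, and a meromorphic germ
\[
\mathbf f=(\mathbf s_0:\dots:\mathbf s_N)\colon
(\C^m\times\C^l,0)\dashrightarrow X.
\]
Put $w=v-v(x)$. The restriction of $\mathbf f$ to the submanifold
$\Sigma=\{w=0\}$ is~$f$.

We use $(x,w)$ as coordinates. The partial derivative of $\mathbf f$ with
respect to $x$ is generically invertible. By Cramer's rule, there are
unique meromorphic vector fields
\[
\eta_j=\frac{\partial}{\partial w_j}+
\sum_i\xi_{ji}\frac{\partial}{\partial x_i}
\quad\text{such that}\quad d\mathbf f(\eta_j)=0 .
\]
We claim that they are holomorphic at the origin.

They are holomorphic near the points of $\Sigma$ where $s_0\neq0$, by
Proposition~\ref{model}(2). Now consider a general point of the
hypersurface $\{g_i=0\}\subset\Sigma$. At this point $\mathbf f$ is
holomorphic, $dg_i\ne0$, and the other factors of $s_0$ do not vanish. By
Proposition~\ref{model}(1), near this point $f$ maps $\{g_i=0\}$
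biholomorphically to an open subset of the smooth locus of
$D_{\mathrm{red}}$. Let $(t,u_2,\dots,u_m)$ be local coordinates on $X$
with $D_{\mathrm{red}}=\{t=0\}$. The zero set of $\mathbf f^*t$ is the
smooth hypersurface $\{\mathbf g_i=0\}$, so $\mathbf f^*t=\tau^e$ for
some $e\geq1$, where $\tau$ is $\mathbf g_i$ times a unit. Then
$(\tau,\mathbf f^*u_2,\dots,\mathbf f^*u_m,w)$ are local coordinates, and
in these coordinates $\eta_j=\partial/\partial w_j$.

Thus the polar set of $\eta_j$ meets $\Sigma$ in a subset of codimension
at least $2$ in~$\Sigma$. Since the polar set is a hypersurface, it does
not contain the origin. This proves the claim.

Following the flows of $\eta_1,\dots,\eta_l$ for the times
$-w_1,\dots,-w_l$, we get a germ of holomorphic retraction $\rho$ onto
$\Sigma$ with $\mathbf f=f\circ\rho$. Neither of the tuples $\mathbf s$
and $s\circ\rho$ has a common factor, so they differ by a unit. Let
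$\Lambda=\{v=dv_0(x)\}$ be the linear subspace tangent to $\Sigma$ at the
origin. Then $\rho|_\Lambda\colon(\Lambda,0)\to(\Sigma,0)$ is
biholomorphic, and $f\circ\rho|_\Lambda$ is given by the algebraic power
series $\mathbf s|_\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
In the coordinates of Proposition~\ref{Nash}, all elements of $K$ are
algebraic over $\C(x_1,\dots,x_m)$. Since $\trdeg K=m$, the $x_i$ are
algebraic over~$K$.
\end{proof}

\section{Cohomology of products}\label{sec:prod}

Both propositions of this section rely on the same algebraic observation.

\begin{lemma}\label{algebra}
Let $V_\nu=\Spec R_\nu$, $\nu=1,2$, be smooth irreducible affine
varieties. Let $B\subset V_1\times V_2$ be an irreducible subvariety of
codimension $c$ that dominates both factors, and let $\kappa$ be its
function field. Let $A_\nu$ be a bounded complex of $R_\nu$-modules in
non-negative degrees, and let $A_1\otimes A_2\to C$ be a morphism of
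bounded complexes of $R_1\otimes R_2$-modules whose cone has no
cohomology in degrees less than~$a$. Then the induced mapping
\[
\bigl(H^0(A_1)\otimes_{R_1}\kappa\bigr)\otimes_\kappa
\bigl(H^0(A_2)\otimes_{R_2}\kappa\bigr)\longrightarrow
H^0(C\Lo_{R_1\otimes R_2}\kappa)
\]
is injective if $c\le a$ and bijective if $c<a$.
\end{lemma}

\begin{proof}
Let $K_\nu$ be the fraction field of $R_\nu$. The field $\kappa$ is a
module over $K_1\otimes K_2$, which is a localization of
$R_1\otimes R_2$, and the terms of $A_1\otimes A_2$ become free over this
localization. Hence
\[
(A_1\otimes A_2)\Lo_{R_1\otimes R_2}\kappa=
(A_1\otimes_{R_1}\kappa)\otimes_\kappa(A_2\otimes_{R_2}\kappa).
\]
Since $\kappa$ is flat over each $R_\nu$, the zeroth cohomology of this
complex is the source of our mapping. The local ring of $V_1\times V_2$
at the generic point of $B$ is regular of dimension $c$, so $\kappa$ has
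flat dimension $c$ over $R_1\otimes R_2$. Therefore the derived tensor
product of the cone with $\kappa$ has no cohomology in degrees less than
$a-c$. The long exact sequence finishes the proof.
\end{proof}

\begin{proposition}\label{injective}
In the setting of Proposition~\ref{model}, assume that $m>2q$. Then
$f\colon G\setminus P\to V$ is injective.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:good}, applied to $G$, it is enough to prove
injectivity on $G'\setminus P$, where $G'$ is a good domain in~$G$. Write
$V=\Spec R$, $n=m-q$, and $P'=P\boxplus P$, and put
\[
A=\A(G',*P),\qquad C=\A(G'\times G',*P').
\]
These are complexes of $R$-modules and of $R\otimes R$-modules
respectively.

\emph{Step 1. The cone of $A\otimes A\to C$ has no cohomology in degrees
less than $2n$.}
For nuclear Fr\'echet spaces $N_1$ and $N_2$, the algebraic tensor
product embeds in the completed one; put
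\[
Q(N_1,N_2)=(N_1\widehat\otimes N_2)/(N_1\otimes N_2).
\]
The completed tensor product is exact on nuclear Fr\'echet spaces (see
\cite[Chapter~IX, \S5]{Dem}). So $Q$ is exact in each variable. It
vanishes if one of the spaces is finite-dimensional.

Let $N=\A(G',kP)$. Then $N\widehat\otimes N=\A(G'\times G',kP')$. By
Theorem~\ref{th:fin}(1), the subcomplex
\[
N'=\bigl(N^0\to\dots\to N^{n-1}\to\bar\partial N^{n-1}\bigr)
\]
is closed and has finite-dimensional cohomology. Thus there is a
quasi-isomorphism from a finite-dimensional complex to~$N'$. By
exactness, the total complexes $Q(N',-)$ and $Q(-,N')$ are acyclic. Hence
$Q(N,N)$ is quasi-isomorphic to $Q(N/N',N/N')$, which is concentrated in
degrees $\ge2n$. It remains to pass to the direct limit over~$k$.

We now apply Lemma~\ref{algebra} to the diagonal of $V\times V$, whose
codimension is $m<2n$. Since $R\subset H^0(A)\subset\M(G')=K$, we
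conclude that
\begin{equation}\label{eq:one}
H^0(C\Lo_{R\otimes R}R)\otimes_RK
\quad\text{is spanned over $K$ by the class of $1$.}
\end{equation}

\emph{Step 2. A cohomology class that detects the diagonal.}
Put
\[
\Gamma=(G\setminus P)\times_V(G\setminus P),\qquad
\Gamma'=\Gamma\cap(G'\times G').
\]
The manifold $\Gamma$ maps locally biholomorphically to $V$, and the
diagonal is open and closed in it. Let $e$ be the function on $\Gamma$
that equals $0$ on the diagonal and $1$ elsewhere. Restriction of forms
defines an $R$-linear mapping
\begin{equation}\label{eq:res}
H^0(C\Lo_{R\otimes R}R)\to H^0(\Gamma',\Oo).
\end{equation}
We claim that $e|_{\Gamma'}$ lies in its image.

We work with the sheaf of $R\otimes R$-algebras $\Oo(*P')$ on
$G\times G$. A finitely presented $\Oo(*P')$-module is locally obtained
from a coherent sheaf by inverting an equation of~$P'$. The same holds
for kernels and cokernels of morphisms between such modules. By the
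Nullstellensatz, such a module is zero if it vanishes outside~$P'$.

Let $L_\bullet\to R$ be a finite resolution by finitely generated
projective $R\otimes R$-modules. Outside $P'$ the mapping $f\times f$ is
flat. By the preceding remark, $\Oo(*P')\otimes_{R\otimes R}L_\bullet$ is
therefore a resolution of the sheaf of rings
$\mathcal S=\Oo(*P')\otimes_{R\otimes R}R$. Outside $P'$ this sheaf
is~$\Oo_\Gamma$.

Let $\mathcal J\subset\mathcal S$ be the ideal generated by the ideal of
the diagonal of $G\times G$. The module $\mathcal J/\mathcal J^2$
vanishes outside $P'$, so it is zero. Hence each stalk of $\mathcal J$ is
generated by a unique idempotent. These idempotents form a global section
of $\mathcal S$ that extends~$e$.

Tensoring the Dolbeault resolution of $\Oo(*P')$ with $L_\bullet$ gives a
bounded complex of fine sheaves that is quasi-isomorphic to~$\mathcal S$.
So our section is represented by a global $0$-cocycle of this complex. On
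the relatively compact subset $G'\times G'$ this cocycle has poles of
bounded order. It thus defines a class in
$H^0(C\otimes_{R\otimes R}L_\bullet)$, which \eqref{eq:res} takes to
$e|_{\Gamma'}$.

\emph{Step 3. Conclusion.}
By \eqref{eq:one} and Step~2, there are $g,h\in R$ with $g\ne0$ such that
$ge=h$ on~$\Gamma'$. Restricting to the diagonal, we get $h=0$. A
non-zero element of $R$ cannot vanish on a non-empty open subset
of~$\Gamma'$. Hence $e=0$ on $\Gamma'$, which means that $\Gamma'$ is the
diagonal.
\end{proof}

The second proposition says that two analytic subsets of a concave
manifold cannot avoid a sufficiently large algebraic correspondence.

\begin{proposition}\label{meet}
Let $G$ be a relatively compact $q$-concave open subset of a complex
manifold $W$ of dimension greater than~$q$. For $\nu=1,2$, suppose that
we are given
\begin{itemize}
\item a closed analytic subset $T_\nu\subset W$ of pure dimension $d_\nu$
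that meets~$G$;
\item a nowhere dense closed analytic subset $S_\nu\subset T_\nu$
containing its singular locus;
\item a local biholomorphism $f_\nu\colon T_\nu\setminus S_\nu\to V_\nu$
to a smooth irreducible affine variety, such that regular functions on
$V_\nu$ pull back to meromorphic functions on~$T_\nu$.
\end{itemize}
Let $B\subset V_1\times V_2$ be an irreducible closed subvariety that
dominates both factors. If $\dim B\ge2q$, then the image of
$f_1\times f_2$ meets~$B$.
\end{proposition}

\begin{proof}
Write $V_\nu=\Spec R_\nu$, and let $\kappa$ be the function field of~$B$.
After shrinking $W$ around $\bar G$, blow up $S_\nu$ in $T_\nu$ and
resolve the singularities. We obtain a projective morphism
$\pi_\nu\colon\tilde T_\nu\to T_\nu$ from a manifold, which is an
isomorphism over $T_\nu\setminus S_\nu$. We also obtain an effective
divisor $E_\nu$ with support $\pi_\nu^{-1}(S_\nu)$ such that
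$\Oo(-E_\nu)$ is relatively ample. Put $M_\nu=\pi_\nu^{-1}(G)$.

Let $\D_{\nu,k}$ be the complex of compactly supported smooth
$(d_\nu,\bullet)$-forms on $M_\nu$ with values in $\Oo(-kE_\nu)$. For
large $k$ the higher direct images of $\omega_{\tilde T_\nu}(-kE_\nu)$
vanish on~$G$, so
\[
H^i(\D_{\nu,k})=
H^i_c\bigl(G,\pi_{\nu*}\omega_{\tilde T_\nu}(-kE_\nu)\bigr).
\]
By Theorem~\ref{th:fin}(2), this space is finite-dimensional for $i>q$.

Let a star denote the space of all linear functionals, with no continuity
required, and put
\[
A_\nu=\varinjlim_k\D_{\nu,k}^*,\qquad
C=\varinjlim_k(\D_{1,k}\otimes\D_{2,k})^*.
\]
We place the dual of the $(d_\nu,d_\nu-i)$-forms in degree $i$, and grade
$C$ accordingly. An element of $R_\nu$ has poles of bounded order on
$M_\nu$, so it maps $\D_{\nu,k+l}$ to $\D_{\nu,k}$ for some~$l$. Thus
$A_\nu$ is a complex of $R_\nu$-modules, and the natural morphism
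$A_1\otimes A_2\to C$ is $R_1\otimes R_2$-linear.

For vector spaces $H_1$ and $H_2$, the mapping
$H_1^*\otimes H_2^*\to(H_1\otimes H_2)^*$ is injective, and it is
bijective if one of the spaces is finite-dimensional. Put
$a=d_1+d_2-2q$.  If $i_1+i_2<a$, then $d_1-i_1>q$ or $d_2-i_2>q$. It
follows that $A_1\otimes A_2\to C$ is injective on cohomology in all
degrees and bijective in degrees less than~$a$. So its cone has no
cohomology in degrees less than~$a$. The codimension of $B$ is at most
$a$, and Lemma~\ref{algebra} applies.

Integration over $M_\nu$ is an element $\iota_\nu\in H^0(A_\nu)$. It is
not annihilated by any non-zero element of $R_\nu$, as one sees by
testing on forms supported away from~$E_\nu$. By the lemma,
\begin{equation}\label{eq:nonzero}
\text{the image of $\iota_1\otimes\iota_2$ in }
H^0(C\Lo_{R_1\otimes R_2}\kappa)\text{ is not zero.}
\end{equation}

Now put $C'=\A(M_1\times M_2,*(E_1\boxplus E_2))$. To a form
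$\gamma\in C'$ assign the functional
$\alpha_1\otimes\alpha_2\mapsto\int\gamma\wedge\alpha_1\wedge\alpha_2$.
With the usual signs, this is an $R_1\otimes R_2$-linear morphism of
complexes $C'\to C$, and it takes $1$ to $\iota_1\otimes\iota_2$.

Suppose that the image of $f_1\times f_2$ misses~$B$. Let
$b_1,\dots,b_t$ generate the ideal of~$B$. These functions have no common
zero on $\tilde T_1\times\tilde T_2$ outside $E_1\boxplus E_2$. By the
Nullstellensatz, locally on $\tilde T_1\times\tilde T_2$ we can write
$\sum h_ib_i=1$, where the $h_i$ are meromorphic with poles on
$E_1\boxplus E_2$. A finite partition of unity on the compact closure of
$M_1\times M_2$ gives the same identity with $h_i$ in the ring~$(C')^0$.
Every module $\operatorname{Tor}_j^{R_1\otimes R_2}((C')^i,\kappa)$ is a
$(C')^0$-module annihilated by $b_1,\dots,b_t$, so it is zero. Hence
$C'\Lo_{R_1\otimes R_2}\kappa=0$, which contradicts~\eqref{eq:nonzero}.
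\end{proof}

\section{Dimension greater than $2q$}\label{sec:large}

We now prove Theorem~\ref{main}. By Lemma~\ref{lem:good}, it is enough to
embed a good domain~$G$. Choose a good domain $G^+\supset\bar G$ and
apply Propositions~\ref{model}, \ref{Nash} and~\ref{injective} to~$G^+$.
This gives a mapping $f\colon F\dashrightarrow X$ that is injective on
$G^+\setminus P$.

\textbf{The charts.}
Finitely many algebraic power series are regular functions on a suitable
\'etale neighborhood of the origin. So, by Proposition~\ref{Nash}, we can
cover $\bar G$ by finitely many connected open sets $W_i\subset G^+$ with
the following data: a smooth irreducible variety $U_i$ of dimension $m$,
a holomorphic open embedding $j_i\colon W_i\to U_i$, and a dominant
rational mapping $p_i\colon U_i\dashrightarrow X$ such that
$f=p_i\circ j_i$. Put $W=\bigcup W_i$ and $U=\coprod U_i$, and let
$p\colon U\dashrightarrow X$ be the union of the~$p_i$.

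Let $U_0\subset U$ be a dense Zariski open subset on which $p$ is an
\'etale morphism. Let $\bar\R$ be the normalization of the closure of
$U_0\times_XU_0$ in $U\times U$. Points of a normalization correspond to
local analytic branches. So the points of $\bar\R$ over $(u_1,u_2)$ are
the irreducible $m$-dimensional analytic germs in $U\times U$ at
$(u_1,u_2)$ on which both projections have generic rank $m$ and
$p\circ\pr_1=p\circ\pr_2$.

Let $\R\subset\bar\R$ be the Zariski open subset where both projections
to $U$ are \'etale. Its points are the graphs of the germs of
biholomorphisms $\gamma$ of $U$ such that $p\circ\gamma=p$. They form a
groupoid under composition. The structure mappings of this groupoid are
holomorphic and rational, and their sources are smooth, so they are
morphisms. Call two points of $U$ \emph{equivalent} if there is a point
of $\R$ over this pair.

\begin{lemma}\label{lem:unique}
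Let $u_1$ and $u_2$ be equivalent to $j_{i_1}(x_1)$ and $j_{i_2}(x_2)$,
where $x_\nu\in W_{i_\nu}$. If $\bar\R$ has a point over $(u_1,u_2)$,
then $x_1=x_2$, and this point is unique and lies in~$\R$.
\end{lemma}

\begin{proof}
Fix identifications of the germs $(U,u_\nu)$ with $(W,x_\nu)$ that turn
$p$ into~$f$. A point of $\bar\R$ becomes an irreducible $m$-dimensional
germ in $W\times W$ at $(x_1,x_2)$. Its general point $(x,x')$ satisfies
$x,x'\notin P$ and $f(x)=f(x')$. Since $f$ is injective on
$G^+\setminus P$, this germ is the diagonal.
\end{proof}

The set of $u\in U$ such that $\R$ has more than one point over $(u,u)$
is constructible. By Lemma~\ref{lem:unique}, it misses the open set
$\bigcup j_i(W_i)$. So does its Zariski closure, which equals its closure
in the classical topology. We remove this closure from $U$, and restrict
$\R$ and $\bar\R$ accordingly.

Now $\R\to U\times U$ is injective and unramified, so it is a
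monomorphism. Thus $\R$ is an \'etale equivalence relation, and
$\XX=U/\R$ is a smooth algebraic space. The image of $U_0\cap U$ is a
dense open subspace of $\XX$ that is isomorphic to an open subset of~$X$.
So $\XX$ is irreducible, with function field~$\M(F)$. The $j_i$ glue to a
mapping $j\colon W\to\XX(\C)$, which is injective by
Lemma~\ref{lem:unique}.

\textbf{The compactification.}
The space $\XX$ need not be separated. This is remedied by the following
lemma, whose proof we postpone.

\begin{lemma}\label{lem:sep}
There exists a separated Zariski open subspace $\XX'\subset\XX$ that
contains $j(G)$.
\end{lemma}

Given the lemma, $j$ is an injective local biholomorphism from $G$ to the
complex manifold associated with~$\XX'$. By Nagata's theorem for
algebraic spaces~\cite{CLO}, $\XX'$ is a dense open subspace of a proper
algebraic space. By resolution of singularities, we may take the latter
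to be smooth. The associated complex manifold is a compact Moishezon
manifold that contains $G$ as an open subset, and its field of
meromorphic functions is $\M(F)$. This proves Theorem~\ref{main}.

\begin{proof}[Proof of Lemma~\ref{lem:sep}]
We use purity of ramification~\cite{Stacks}: for a generically \'etale
morphism from a normal variety to a smooth variety, the locus where the
morphism is not \'etale has pure codimension one. Hence every irreducible
component $B$ of $\bar\R\setminus\R$ has dimension $m-1$. Let
$\TT_1,\TT_2\subset\XX$ be the closures of the images of $B$ under the
two projections, with their reduced structure. We claim that at least one
of them misses $j(G)$.

Suppose not. The sets $T_\nu=j^{-1}(\TT_\nu)$ are closed analytic subsets
of $W$ of pure dimension $\dim\TT_\nu$, and they meet~$G$. An algebraic
space has a dense open subspace that is a scheme (see~\cite{Kn}). So we
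can choose dense open subspaces $V_\nu\subset\TT_\nu$ that are smooth
affine varieties. Put $S_\nu=j^{-1}(\TT_\nu\setminus V_\nu)$, and let
$f_\nu$ be the restriction of $j$ to $T_\nu\setminus S_\nu$. Locally $j$
is an open embedding in $U$ followed by the \'etale morphism $U\to\XX$.
Therefore these data satisfy the hypotheses of Proposition~\ref{meet}.

Let $B_0\subset V_1\times V_2$ be the image of the dense open part of $B$
that lies over $V_1\times V_2$. It is an irreducible constructible set
that dominates both factors. The morphism $\bar\R\to\XX\times\XX$ has
finite fibers, so
\[
\dim B_0=m-1\ge2q .
\]
By Proposition~\ref{meet}, the image of $f_1\times f_2$ meets the closure
of~$B_0$. This image is open in the classical topology, so it meets $B_0$
itself. Thus some point of $B$ lies over a pair $(u_1,u_2)$ as in
Lemma~\ref{lem:unique}. By that lemma the point belongs to $\R$, which
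contradicts the choice of~$B$. This proves the claim.

For each of the finitely many components $B$, remove from $\XX$ one of
$\TT_1$, $\TT_2$ that misses $j(G)$. Let $\XX'$ be the remaining open
subspace and $U'$ its preimage in~$U$. Over $U'\times U'$ we have
$\R=\bar\R$. So there the monomorphism $\R\to U\times U$ is finite, and
hence a closed embedding. This means that $\XX'$ is separated.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nbhd}]
We may assume that the codimension $q$ of $Y$ is positive. By
Proposition~\ref{tubes}, $Y$ has a connected $q$-concave
neighborhood~$F_0$. We have $\dim F_0>2q$. Since $\M(F)\subset\M(F_0)$,
Theorem~\ref{th:And} gives $\trdeg\M(F_0)=\dim F_0$. Now apply
Theorem~\ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:proj}]
Let $g\colon F\to\PP^N$ have discrete fibers. By Theorem~\ref{th:And},
the Zariski closure $Z$ of $g(F)$ has dimension $m$, and $\M(F)$ is a
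finite extension of its function field. Let $Z'$ be the normalization of
$Z$ in $\M(F)$; it is a projective variety. A meromorphic function that
is integral over a ring of holomorphic functions is holomorphic. Hence
$g$ lifts to a holomorphic mapping $g'\colon F\to Z'$.

The mapping $g'$ has discrete fibers and $Z'$ is normal of dimension $m$,
so $g'$ is open. Since $Z'$ is a model of $\M(F)$,
Proposition~\ref{injective} shows that $g'$ is injective on a dense open
subset of every good domain. A continuous open mapping of Hausdorff
spaces that is injective on a dense open subset is injective. So $g'$ is
injective on $F$, and by normality it is biholomorphic onto an open
subset of~$Z'$. It remains to resolve the singularities of~$Z'$.
\end{proof}

\section{Dimension at most $2q$}\label{sec:small}

Finally, we prove Proposition~\ref{sharp}. Put $n=m-q$, so that $n\ge1$
and $2n\le m$. On an elliptic curve, take a stable vector bundle of rank
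$n$ and degree $2n+1$. Its space of sections has dimension $2n+1$. Its
slope exceeds $2$, so its first cohomology vanishes after twisting by any
line bundle of degree~$-2$. Hence its sections embed the associated
$\PP^{n-1}$-bundle $Y_0$ in $\PP^{2n}\subset\PP^m$.

The normal bundle of $Y_0$ is a quotient of the restriction of the
tangent bundle of $\PP^m$, so it is Griffiths positive. Since
$\pi_1(Y_0)\cong\mathbb Z^2$, there is a connected unramified double
covering $Y\to Y_0$. By Proposition~\ref{tubes}, it extends to a
connected unramified double covering $F\to F_0$ of a $q$-concave
neighborhood of~$Y_0$. The manifold $F$ is $q$-concave, and the normal
bundle of $Y$ in $F$ is Griffiths positive. Denote the covering
involution by~$\sigma$.

A meromorphic function on a connected neighborhood of a connected
projective subvariety of positive dimension in $\PP^m$ is
rational~\cite{Barth}. So $\M(F_0)=\C(T_1,\dots,T_m)$. Suppose that
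$h\in\M(F)$ is non-zero and $\sigma^*h=-h$. Then $h^2$ is a rational
function on~$\PP^m$. Every component of its divisor meets $Y_0$, and
therefore has even multiplicity, because the covering is unramified. So
$h^2$ is the square of a rational function. This forces $\sigma^*h=h$, a
contradiction. Thus $\M(F)=\C(T_1,\dots,T_m)$.

The same argument applies to arbitrarily small neighborhoods $F_0$.
Hence, near $Y$, no meromorphic function defined on a neighborhood of $Y$
separates $x$ from $\sigma(x)$. On a Moishezon manifold, meromorphic
functions separate the points outside a proper analytic subset. Therefore
no neighborhood of $Y$ in $F$ is biholomorphic to an open subset of a
Moishezon manifold. This proves Proposition~\ref{sharp}.

\end{document}
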